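\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}

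\begin{document}
\title[Nonstable $K$-theory of $*$-regular rings]{Double quivers and the nonstable $K$-theory\\ of $*$-regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sM$ be a finitely generated conical refinement monoid. We show that $\sM$ is the monoid of finitely generated projective modules over a von Neumann regular algebra with a positive definite involution. The same holds for a larger class of monoids with finitely many order-ideals. In particular, the graph monoid of every finite quiver is realized by a $*$-regular ring, and every countable abelian group is the $K_0$-group of a purely infinite simple $*$-regular ring. The rings are obtained by inverting a self-dual family of linear matrices over the path algebra of a double quiver.
\end{abstract}
\maketitle

\section{Introduction}

For a unital ring $R$, let $V(R)$ be the monoid of isomorphism classes of finitely generated projective right $R$-modules. If $R$ is von Neumann regular, then $V(R)$ is a conical refinement monoid. The \emph{realization problem} asks which countable conical refinement monoids arise in this way. Ara and Brustenga \cite{AB07} realized graph monoids by embedding the Leavitt path algebra $L(E)$ of a quiver $E$ in a regular algebra $Q(E)$ with the same monoid. In \cite{AB10} they described the torsion modules of the localization $L(E)\to Q(E)$ through finite-dimensional representations of a quiver, and used them to compute the $K$-theory of $Q(E)$. Ara, Bosa and Pardo \cite{ABP} later realized all finitely generated conical refinement monoids; see \cite{ABCPV} for recent progress.

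The regular rings attached to operator algebras have more structure. They are \emph{$*$-regular}: they carry an involution for which $a^*a=0$ implies $a=0$. The constructions above lose this feature. Indeed, Ara and Menal \cite{AM} proved that $a^*a=1$ implies $aa^*=1$ in every $*$-regular ring, and over a positive definite field the involution of $L(E)$ extends to $Q(E)$ only when no cycle of $E$ has an exit \cite{AV}. Handelman asked whether every $*$-regular ring is directly finite, or even unit-regular \cite[Problem 48]{Goo}; see \cite{ARV,Her23}. A positive answer to the second question would mean that only cancellative monoids are realized by $*$-regular rings. A counterexample built from shift operators is proposed in \cite{Her24}, but that ring contains a non-unitary isometry, so by \cite{AM} it is not $*$-regular.

The purpose of this paper is to solve the realization problem for $*$-regular rings in the finitely generated case, and somewhat beyond. Throughout, $k$ is the field of algebraic numbers with complex conjugation, and involutions are conjugate-linear. An involution is \emph{positive definite} if $\sum a_i^*a_i=0$ forces all $a_i=0$. All matrix rings over a regular ring with such an involution are $*$-regular. A monoid is \emph{separative} if $2a=a+b=2b$ implies $a=b$. Its \emph{simple subquotients} are the monoids $I/J$, where $J\subsetneq I$ are order-ideals with no order-ideal strictly between them.

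\begin{theor}\label{main}
Let $\sM$ be a countable separative conical refinement monoid with finitely many order-ideals. Assume that each simple subquotient of $\sM$ is isomorphic to $\N$ or to a group with a zero adjoined. Then for every order-unit $u\in\sM$ there is a countable regular $k$-algebra $R$ with a positive definite involution such that $(V(R),[R])\cong(\sM,u)$.
\end{theor}

\begin{cor}\label{cor}
The following are realized by regular $k$-algebras with positive definite involution.
\begin{enumerate}
\item Every finitely generated conical refinement monoid, and in particular $V(L(E))$ for every finite quiver $E$.
\item Every countable abelian group with a distinguished element, as $(K_0(R),[R])$ with $R$ purely infinite simple.
\item A stably finite monoid which is not cancellative.
\end{enumerate}
\end{cor}

In particular, both of Handelman's questions have a negative answer. We do not settle the realization problem for arbitrary countable monoids, and our method does not cover fields of positive characteristic.

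The proof does not use the earlier realization theorems. It reverses the point of view of \cite{AB10}: we first build the category of torsion modules, and obtain the ring by inverting it. We work over a double quiver, in which an arrow and its adjoint are independent. Thus the defining isomorphisms are not isometries, and the obstruction of \cite{AM} does not arise. The main task is to make the torsion category large enough to give a regular ring, while keeping a positive definite inner product and creating no unwanted isomorphisms.

Several ideas are borrowed. Linearization and the link between localizations and abelian subcategories go back to Cohn and Schofield \cite{Sch}. The certificates in Lemma \ref{cert} are like those used for elliptic pencils by Klep, Pascoe and Vol\v{c}i\v{c} \cite{KPV}. Compression to finite dimensions is a standard device in free real algebraic geometry \cite{HMP}. Building a regular ring one prime at a time follows \cite{Ara10,ABP}.

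Section 2 introduces pencils and their modules. Section 3 gives two ways of solving a linear system while preserving positivity. In Section 4 we study the families of pencils to be inverted, which we call walls. Section 5 constructs a maximal wall with prescribed $K$-theory and describes the resulting localization. The theorem is proved in Section 6.

\section{Pencils over a double quiver}

Let $C$ be a countable set. Fix a quiver with vertex set $C$ and countably infinitely many arrows from any vertex to any vertex. Its double has an additional reversed arrow $x^*$ for each arrow $x$. Let $\cA_{uv}$ be the $k$-span of the arrows of the double from $v$ to $u$, together with the trivial path $1_v=1_v^*$ if $u=v$.

A \emph{pencil} is a finite matrix whose rows and columns are labelled by vertices, such that an entry in a row labelled $u$ and a column labelled $v$ lies in $\cA_{uv}$. It may have no rows or no columns. Its \emph{length} is the number of rows plus the number of columns. A \emph{scalar matrix} is a labelled matrix over $k$ whose entries vanish where the two labels differ; we also regard it as a pencil, using the $1_v$. A morphism $K\to L$ is a pair of scalar matrices $(\phi_1,\phi_2)$ with $L\phi_1=\phi_2K$.

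Pencils are finite-dimensional representations of a bipartite quiver, so they form an abelian category with objects of finite length. Up to isomorphism, a subpencil $K\subseteq L$ is a block decomposition
\[
L=\begin{pmatrix}K&*\\0&L/K\end{pmatrix}.
\]
The conjugate transpose $L\mapsto L^*$ is an exact duality. We say that $L$ has \emph{independent rows} if $ZL\ne0$ for every nonzero scalar matrix $Z$, and similarly for columns.

A \emph{module} $M$ consists of $C$-graded vector spaces $M_1,M_2$ of at most countable dimension and bilinear maps $\cA_{uv}\times M_1^v\to M_2^u$. The elements $1_v$ need not act bijectively. These are the left modules over the path algebra $\Lambda$ of a bipartite quiver. A pencil $L$ induces a map $L_M$ from columns with entries in $M_1$ to columns with entries in $M_2$, the entries having the appropriate labels.

For a column $w$ in the target of $L_M$, let $M[L,w]$ be the module obtained by adjoining to $M_1$ a column $y$ of new generators, subject to $Ly=w$. Put $N_L=0[L,0]$. If $L$ has independent rows, there is an exact sequence
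\begin{equation}\label{ses}
0\longrightarrow M\longrightarrow M[L,w]\longrightarrow N_L\longrightarrow0.
\end{equation}

\begin{lem}\label{solutions}
Let $L$ have independent rows, and put $M'=M[L,w]$.
\begin{enumerate}
\item If $\Hom(L,K)=0$ and $w'$ has entries in $M_2$, then every solution of $Kx=w'$ in $M'$ lies in $M$.
\item If $\End(L)=k$ and $w\notin\im L_M$, then $\ker L_{M'}=\ker L_M$.
\item $\ker K_{N_L}\cong\Hom(L,K)$ for every pencil $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x=Zy+m$, with $Z$ scalar and $m$ a column over $M_1$. Then $Kx=w'$ holds in $M'$ if and only if there is a scalar matrix $Z'$ with
\[
KZ=Z'L,\qquad Km-w'=-Z'w.
\]
This gives (1) and (3). In (2) we get $Z=Z'=\lambda\in k$ and $Lm=-\lambda w$, so $\lambda=0$.
\end{proof}

A \emph{form} on $M$ is a family of pairings $M_1^v\times M_2^v\to k$, conjugate-linear in the first variable, with
\[
\langle m,am'\rangle=\ol{\langle m',a^*m\rangle}\qquad(m\in M_1^u,\ m'\in M_1^v,\ a\in\cA_{uv}).
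\]
Columns are paired by summing over their entries. A form is \emph{positive}, or \emph{semidefinite}, if the Hermitian forms $\langle m,1_vm'\rangle$ on the spaces $M_1^v$ are positive definite, or positive semidefinite. A \emph{positive module} is a module with $\dim M_1<\infty$ and a positive form. A \emph{positive extension} of it is a positive module containing it, with a form extending the given one.

\begin{defi}
A nonzero pencil is \emph{dissipative} if it is isomorphic to a square pencil $D$ such that $D+D^*$ is a positive semidefinite scalar matrix, possibly zero.
\end{defi}

The dual of a dissipative pencil is dissipative.

\begin{lem}\label{cert}
Call a nonzero scalar matrix $Z$ a \emph{certificate} for $L$ if $\Pi=ZL+L^*Z^*$ is a positive semidefinite scalar matrix.
\begin{enumerate}
\item If $L$ has a certificate $Z$, then $L$ has a dissipative quotient, which is proper unless $Z$ is invertible.
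\item If $N_L$ has no positive form, then $L$ has a certificate with $\Pi\neq0$.
\item If $\Hom(L,L^*)\ne0$, then $L$ has a certificate.
\end{enumerate}
In particular, if $K$ has no dissipative subpencil, then $N_{K^*}$ has a positive form and $\Hom(K^*,K)=0$.
\end{lem}

\begin{proof}
(1) For a homogeneous scalar vector $\xi\in\ker Z^*$ we have $\xi^*\Pi\xi=0$. Hence $\Pi\xi=0$, and so $ZL\xi=0$. Let $\iota$ be an isometric scalar matrix with image $\im Z=(\ker Z^*)^\perp$. Then $D=\iota^*ZL\iota$ is dissipative, and $(\iota^*,\iota^*Z)$ is an epimorphism $L\to D$. It is an isomorphism only if $Z$ is invertible.

(2) Let $y$ be the column of generators of $N_L$, and let $k_0=k\cap\mathbb R$. The formula $\varphi(Y)=\langle y,Yy\rangle$ identifies the forms on $N_L$ with the $k_0$-linear functionals on the self-adjoint pencils $Y$ of the appropriate size that vanish on the space $\mathcal L$ of all $ZL+L^*Z^*$. The form is positive exactly when $\varphi(\Pi)>0$ for every nonzero positive semidefinite scalar $\Pi$.

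Suppose that $\mathcal L$ contains no such $\Pi$. The finite-dimensional separation theorem, which holds over the real closed field $k_0$, gives a strictly positive functional on the self-adjoint scalar matrices that vanishes on those in $\mathcal L$. It extends to a functional vanishing on $\mathcal L$.

(3) If $L^*\phi_1=\phi_2L$, then both $Z=\phi_2-\phi_1^*$ and $Z=i(\phi_2+\phi_1^*)$ satisfy $ZL+L^*Z^*=0$. They are not both zero unless $(\phi_1,\phi_2)=0$.
\end{proof}

\section{Extension of positive forms}

\begin{defi}
A pencil $L$ with independent rows is \emph{good} if the following holds. Whenever $M$ is a positive module, $w\perp\ker L^*_M$ and $w\notin\im L_M$, the form of $M$ extends to a positive form on $M[L,w]$.
\end{defi}

This property depends only on the isomorphism class of $L$. We have two ways of checking it.

\begin{prop}\label{positive}
Let $L$ have independent rows and $\End(L)=k$. Assume that $L\cong L^*$ or $\Hom(L,L^*)=0$. If $N_L$ has a positive form, then $L$ is good.
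\end{prop}

\begin{proof}
Let $M$ and $w$ be as in the definition, and put $M'=M[L,w]$. By Lemma \ref{solutions}, $\ker L^*_{M'}=\ker L^*_M$.

The algebra $\Lambda$ has an involution that exchanges the two copies of each vertex and sends $a$ to $a^*$. It makes the conjugate space $\ol M$ a right $\Lambda$-module. A form on $M$ is the same as a linear functional $\varphi$ on $\ol M\otimes_\Lambda M$ with $\varphi(\ol n\otimes m)=\ol{\varphi(\ol m\otimes n)}$.

Since $L$ has independent rows, the defining presentation of $N_L$ is a projective resolution. It gives $\Tor_1^\Lambda(\ol{N_L},X)=\ker L^*_X$ for every module $X$. Apply this and \eqref{ses} to the two maps
\[
\ol M\otimes_\Lambda M\longrightarrow\ol{M'}\otimes_\Lambda M\longrightarrow\ol{M'}\otimes_\Lambda M'.
\]
The kernel of the first consists of the elements $\sum_i\ol{w_i}\otimes\psi_i$ with $\psi\in\ker L^*_M$. The kernel of the second consists of the elements $\sum_i\ol{\psi_i}\otimes w_i$ with $\psi\in\ker L^*_{M'}=\ker L^*_M$. Hence the kernel of the composite is spanned by these two kinds of elements.

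The form of $M$ vanishes on them, because $w\perp\ker L_M^*$. It therefore extends to a linear functional on $\ol{M'}\otimes_\Lambda M'$, and after symmetrizing, to a form on $M'$. Finally, add a large multiple of the pullback of a positive form on $N_L=M'/M$. As $\dim M_1'<\infty$, the result is positive.
\end{proof}

The \emph{compression} $M^c$ of a positive module $M$ is the inner product space $M_1$, with $a\in\cA_{uv}$ acting by the operator $a^c$ defined by $\langle m,a^cm'\rangle=\langle m,am'\rangle$. We regard it as a module with $M^c_1=M^c_2$. There is a form-preserving homomorphism $M\to M^c$ which is the identity on $M_1$. Since $M^c$ is finite-dimensional, $\im L_{M^c}=(\ker L^*_{M^c})^\perp$ for every pencil $L$.

\begin{prop}\label{compress}
Let $D$ have independent rows and no proper dissipative subpencil. Let $M$ be a positive module and $w\notin\im D_M$. Suppose that $Dy=w$ has a solution in the compression of every positive extension of $M$. Then the form of $M$ extends to a positive form on $M[D,w]$.
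\end{prop}

\begin{proof}
Each solution gives a homomorphism from $M[D,w]$ to a compression. Pulling back, we get a semidefinite form extending that of $M$. An average of finitely many of these forms is again such an extension.

Suppose that no average is positive. Since $M[D,w]_1$ is finite-dimensional, it contains a nonzero homogeneous vector which is null for all these forms. This vector is not in $M_1$, so after a change of basis in the columns of $D$ it is $y_1-m$, with $m\in M_1$. Write $D=(d\ \,K)$, where $d$ is the first column, and put $w'=w-dm$. Then $Kx=w'$ is solvable in the compression of every positive extension of $M$, but it is not solvable in $M$.

Choose linear functionals $f_i$ on the homogeneous components of $M_2$, one for each row, such that $f=\sum_if_i$ vanishes on $\im K_M$ and $f(w')=1$. The proper subpencil $K$ has no dissipative subpencil, so $N=N_{K^*}$ has a positive form by Lemma \ref{cert}. Let $\psi$ be the column of generators of $N$. Define a form on $M\oplus N$ by using the given form on $M$, a large multiple of the positive form on $N$, and
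\[
\langle\psi_i,n\rangle=f_i(n),\qquad\langle m',a\psi_i\rangle=\ol{f_i(a^*m')}\qquad(n\in M_2,\ m'\in M_1).
\]
This respects the relation $K^*\psi=0$ because $f$ vanishes on $\im K_M$. We obtain a positive extension of $M$. A solution $x$ in its compression gives
\[
1=\langle\psi,w'\rangle=\langle\psi,Kx\rangle=\langle K^*\psi,x\rangle=0,
\]
a contradiction.
\end{proof}

In particular, each $1\times1$ pencil $1_v$ is good, since it acts as the identity in every compression.

\section{Walls}

\begin{defi}
A \emph{wall} is a set $\cG$ of pencils, containing all the $1_v$ and closed under duality up to isomorphism, such that $\End(G)=k$ and $\Hom(G,G')=0$ for distinct $G,G'\in\cG$. It is \emph{good} if all its members are good.
\end{defi}

A zero column of $G$ would give a nonzero noninvertible morphism $1_v\to G$. So the members of a wall have independent columns and, dually, independent rows.

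Let $\cW$ be the closure of $\cG$ under extensions. It is closed under kernels, images and cokernels, and its simple objects are the members of $\cG$ \cite[1.2]{Rin}. Let $\cI$ be the class of subpencils of members of $\cW$. It is closed under extensions, since the off-diagonal block of an extension can be extended to the larger pencils. The dual class $\cI^*$ consists of the quotients of members of $\cW$, and $\cI\cap\cI^*=\cW$.

Every pencil $L$ has a largest subpencil $tL$ in $\cI^*$. We call $L$ \emph{torsion-free} if $tL=0$, or equivalently if $\Hom(G,L)=0$ for all $G\in\cG$. The quotient $L/tL$ is always torsion-free. A torsion-free pencil has independent columns, so it has at least one row if it is nonzero.

We call $L$ \emph{decided} if it has a subpencil in $\cI^*$ with quotient in $\cI$. This property is self-dual and is preserved when $\cG$ is enlarged. It implies $L/tL\in\cI$. Indeed, if $K\subseteq W\in\cW$, then $tK\in\cW$ and $K/tK\subseteq W/tK\in\cW$.

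\begin{prop}\label{completion}
Let $\cG$ be a good wall and $M$ a positive module. There is an increasing sequence of positive extensions of $M$ whose union $\cV$ has the following properties.
\begin{enumerate}
\item $\im G_\cV=(\ker G^*_\cV)^\perp$ and $\ker G_\cV=\ker G_M$ for all $G\in\cG$.
\item If $K$ is torsion-free and $w$ has entries in $M_2$, then every solution of $Kx=w$ in $\cV$ lies in $M$.
\item The $1_v$ identify $\cV_1$ with $\cV_2$, making $\cV$ an inner product space on which $a^*$ is the adjoint of $a$. Every member of $\cW$ is invertible modulo adjointable operators of finite rank, and $\im K^*_\cV=(\ker K_\cV)^\perp$ for all $K\in\cI$.
\end{enumerate}
Suppose further that integers $m_G\ge0$ are given, with $m_G=0$ unless $N_G$ has a positive form. Then there is also such a union satisfying \emph{(3)} and the first equality in \emph{(1)}, with $\dim\ker G_\cV=\dim\ker G_M+m_G$.
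\end{prop}

\begin{proof}
Run through the countably many pairs $(G,w)$, where $G\in\cG$ and $w$ is a column over one of the modules constructed so far. If $w$ is orthogonal to the kernel of $G^*$ and is not in the image of $G$, replace the current module $M'$ by $M'[G,w]$, with a positive form. Lemma \ref{solutions} gives (1) and (2). For the last assertion, interleave steps that add the orthogonal summands $N_G^{m_G}$, and use Lemma \ref{solutions}(3).

By positivity $1_v$ is injective, so it is bijective by (1). Each $G\in\cG$ maps $(\ker G)^\perp$ bijectively onto $(\ker G^*)^\perp$, and $G^*$ does the reverse. Both kernels are finite-dimensional. So $G$ is invertible modulo adjointable operators of finite rank, and hence so is every member of $\cW$.

It follows that each $K\in\cI$ satisfies $TK=1-f$, with $T$ and $f$ adjointable and $f$ of finite rank. Then $\im K^*$ contains $(\im f)^\perp$, so it is the orthogonal complement of a finite-dimensional subspace. It therefore equals its double orthogonal, which is $(\ker K)^\perp$.
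\end{proof}

\begin{lem}\label{nodiss}
If $\cG$ is good, then a torsion-free pencil in $\cI$ has no dissipative subpencil.
\end{lem}

\begin{proof}
Apply Proposition \ref{completion} to the module with $M_1=0$ and $M_2^v=k$ for all $v$. On $\cV$, the members of $\cW$ are bijective, those of $\cI$ are injective, and those of $\cI^*$ are surjective. By (2), a nonzero torsion-free pencil is not surjective.

Let $D\in\cI$ be dissipative, with $D+D^*=\Pi$. If $D^*x=0$, then $\langle x,\Pi x\rangle=0$, so $\Pi x=0$. Thus $Dx=0$ and $x=0$. Hence $D^*$ is bijective on $\cV$. Write $D^*=W/K$ with $W\in\cW$. Then $K$ is bijective too, so $K/tK$ is surjective and must be zero. Thus $K\in\cI\cap\cI^*=\cW$. It follows that $D\in\cW$, and so $D$ is not contained in a torsion-free pencil.
\end{proof}

We now give two ways of enlarging a good wall. Call a nonzero pencil $L$ \emph{critical} if $L$ and $L^*$ are torsion-free and all their proper subpencils lie in $\cI$.

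If $L$ is not decided but all its proper subquotients are, then $L$ is critical. Indeed, if $tL\neq0$, then $L/tL$ is decided and torsion-free, so it lies in $\cI$ and $L$ is decided. Thus $L$ is torsion-free, and its proper subpencils are torsion-free and decided. The same applies to $L^*$.

\begin{prop}\label{critical}
Let $\cG$ be a good wall and let $L$ be critical. Adjoining $L$, and also $L^*$ if $L^*\not\cong L$, gives a good wall. If $L$ is not dissipative, then neither $L$ nor $L^*$ has a dissipative subpencil.
\end{prop}

\begin{proof}
There are no nonzero morphisms between $\{L,L^*\}$ and $\cG$ in either direction. The proper quotients of $L$ and $L^*$ lie in $\cI^*$. So a nonzero morphism between two of $L,L^*$ is injective, and is an isomorphism by length. As $k$ is algebraically closed, we obtain a wall. By Lemma \ref{nodiss}, no proper subpencil of $L$ or $L^*$ is dissipative, which proves the last assertion.

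By symmetry it remains to show that $L$ is good. If $N_L$ has a positive form, use Proposition \ref{positive}. Otherwise, since $L$ has no proper dissipative quotient, Lemma \ref{cert} gives an invertible certificate with $\Pi\neq0$. So we may assume that $L+L^*=\Pi\ne0$.

Let $M$ be positive, with $w\perp\ker L^*_M$ and $w\notin\im L_M$. Let $\iota$ be an isometric scalar matrix with image $\ker\Pi$. Then $K=L^*\iota$ is a proper subpencil of $L^*$, so $K\in\cI$. Apply Proposition \ref{completion} to $\cG$ and $M$. Since $L^*$ is torsion-free,
\[
\iota\ker K_\cV\subseteq\ker L^*_\cV=\ker L^*_M.
\]
Hence $\iota^*w\in(\ker K_\cV)^\perp=\im K^*_\cV$. That is, $\iota^*w=\iota^*Lx$ for some $x$ in one of the positive extensions $M'\subseteq\cV$. Also $w\notin\im L_{M'}$, because $L$ is torsion-free.

Consider the compression of any positive extension of $M'$, and a vector $\psi$ in it with $L^*\psi=0$. Then $\Pi\psi=0$, so $\psi=\iota\iota^*\psi$ and
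\[
\langle\psi,w\rangle=\langle\psi,Lx\rangle=\langle L^*\psi,x\rangle=0.
\]
Thus $Ly=w$ is solvable in that compression. Proposition \ref{compress} gives a positive form on $M'[L,w]$, which we restrict to $M[L,w]$.
\end{proof}

\begin{prop}\label{border}
Let $\cG$ be a good wall, and let $K$ be a nonzero torsion-free pencil with no dissipative subpencil. Let $z$ be a matrix with the same rows as $K$ and at least one column. Assume that its entries are distinct arrows of the original quiver, and that neither they nor their adjoints occur in $K$ or in $\cG$. Put $W=(K\ \,z)$. Then $\cG\cup\{W,W^*\}$ is a good wall, $W\not\cong W^*$, and both $N_W$ and $N_{W^*}$ have positive forms.
\end{prop}

\begin{proof}
We compare the coefficients of the arrows $z_{ij}$. Let $L$ be a pencil in which they do not occur. If $L\phi_1=\phi_2W$, then $\phi_2=0$. So $\Hom(W,L)=0$ when $L$ has independent columns. If $W\phi_1=\phi_2L$, then $\phi_1$ takes values in the columns of $K$. So $\Hom(L,W)=\Hom(L,K)$.

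Taking $L\in\cG$ or $L=W^*$, we get $\Hom(W,G)=\Hom(G,W)=0$ for $G\in\cG$, and $\Hom(W,W^*)=0$. By duality and Lemma \ref{cert},
\[
\Hom(W^*,W)=\Hom(W^*,K)\cong\Hom(K^*,W)=\Hom(K^*,K)=0.
\]
If $W\phi_1=\phi_2W$, the same comparison shows that $\phi_2=\lambda\in k$. Then $\phi_1=\lambda$, since $W$ has independent columns. So we have a wall.

Comparing coefficients once more, $W$ has no certificate, and a certificate for $W^*$ has the form $(Z\ \,0)$ with $Z$ a certificate for $K^*$. There is none, by Lemma \ref{cert}(1). Now apply Lemma \ref{cert}(2) and Proposition \ref{positive}.
\end{proof}

\section{A regular localization with prescribed $K$-theory}

In this section we fix a countable abelian group $\Gamma$, a nonempty countable set $S$, a homomorphism $\sigma\colon\Z^{(S)}\to\Gamma$ and a subset $H\subseteq\Gamma$. We assume one of the following.
\begin{enumerate}
\item[(I)] $H=\Gamma$.
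\item[(II)] There is a surjection $\deg\colon\Gamma\to\Z$ with kernel $\im\sigma$, and $H$ is the set of elements of positive degree.
\end{enumerate}
We take $C=H$ as the set of vertices. For a finite list $X$ of vertices, let $|X|\in\Gamma$ be their sum. For a pencil $L$ put
\[
\chi(L)=|\text{rows of }L|-|\text{columns of }L|.
\]
This function is additive on extensions and vanishes on dissipative pencils. Also $\chi(L^*)=-\chi(L)$.

\begin{prop}\label{complete}
There are a good wall $\cG$ and vectors $n_G\in\Z^{(S)}$, for $G\in\cG$, with the following properties.
\begin{enumerate}
\item $n_{G^*}=-n_G$ and $\chi(G)+\sigma(n_G)=0$. Moreover $n_G=0$ unless $N_G$ and $N_{G^*}$ have positive forms.
\item If $X$ is a nonempty list, $u$ is a vertex and $|X|=u+\sigma(n)$, then some $G\in\cG$ has columns $X$, a single row $u$, and $n_G=n$.
\item Every pencil is decided. For each nonzero torsion-free $K$ there is a single column $z$ with $(K\ \,z)\in\cG$.
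\end{enumerate}
\end{prop}

\begin{proof}
Split the arrows into batches $0,1,2,\dots$, each containing infinitely many arrows from any vertex to any vertex. Start with the $1_v$, with vector $0$. To obtain (2), apply Proposition \ref{border} repeatedly to pencils with one row and no columns, using arrows from batch $0$. Note that a union of a chain of good walls is a good wall.

We then perform rounds $0,1,2,\dots$. In round $j$ we run through all the pencils $L$ that involve only batches $\le j$. All notions refer to the current wall.
\begin{itemize}
\item[(a)] If $L$ is critical and $\chi(L)\in\im\sigma$, adjoin $L$ and $L^*$ by Proposition \ref{critical}. Choose $n_L$ with $\chi(L)+\sigma(n_L)=0$, taking $n_L=0$ if $\chi(L)=0$.
\item[(b)] Suppose that (a) does not apply, that $L$ is nonzero and torsion-free, that $L$ is critical or lies in $\cI$, and that $\chi(L)\in H$. Take a column $z$, labelled $\chi(L)$, of unused arrows from batch $j+1$. Adjoin $(L\ \,z)$ and its dual, with vector $0$.
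\end{itemize}
In (a), if $\chi(L)\neq0$ then $L$ is not dissipative. By Proposition \ref{critical} and Lemma \ref{cert}, we then have $L\not\cong L^*$, and $N_L$ and $N_{L^*}$ have positive forms. In (b), $L$ has no dissipative subpencil, by Proposition \ref{critical} or Lemma \ref{nodiss}, so Proposition \ref{border} applies. Thus the union $\cG$ is a good wall satisfying (1) and (2).

Suppose that all pencils of length $<d$ over the batches $\le j$ are decided at the start of some round numbered at least $j$. During that round, a pencil $L$ of length $d$ over those batches is always decided or critical. Either $\chi(L)\in\im\sigma$, or one of $\chi(L),\chi(L^*)$ lies in $H$. So $L$ is decided by the end of the round. By induction, every pencil is eventually decided.

Let $K\neq0$ be torsion-free for $\cG$. It is torsion-free at every stage, so it lies in $\cI$ from some round on. Rule (b) will then be applied to $K$, provided $\chi(K)\in H$. This is automatic in case (I).

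In case (II), $\deg\chi$ vanishes on the wall. We claim that at every stage $\deg\chi>0$ on all nonzero proper subpencils of members of the wall. This implies $\deg\chi(K)>0$ for every nonzero torsion-free $K\in\cI$. To see this, embed $K$ in $W\in\cW$ and intersect it with a filtration of $W$ with factors in the wall. All the resulting factors have $\deg\chi\geq0$. The first nonzero one is a subpencil of $K$, so it is a proper subpencil of a member of the wall.

The claim is clear for $1_v$, and it passes from $G$ to $G^*$. It is preserved by (a), because the proper subpencils of a critical pencil are torsion-free members of $\cI$. Now consider a nonzero proper subpencil of a bordered pencil $(L\ \,z)$. If it lies in $L$, then it equals $L$ or is a torsion-free member of $\cI$, and in both cases $\deg\chi>0$. Otherwise it has a column involving $z$. It then contains all the rows but not all the columns, so again $\deg\chi>0$.
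\end{proof}

Fix this wall. For each $s\in S$, apply the last part of Proposition \ref{completion} with $m_G=\max(n_G(s),0)$, starting from a module with $M_1=0$ and every $M_2^v$ infinite-dimensional. Call the result $\cV_s$. For a list $X$ of vertices, let $\cV_s^X$ be the orthogonal sum of the corresponding components of $\cV_s$.

Let $\cB$ be the additive category whose objects are the finite lists of vertices, and whose morphisms $X\to X'$ are the families $r=(r_s)$ of adjointable maps $\cV_s^X\to\cV_s^{X'}$. Let $\cF$ be the ideal of families with $\sum_s\operatorname{rank}r_s<\infty$. A morphism which is invertible modulo $\cF$ has a Fredholm index $\ind r\in\Z^{(S)}$. Each $G\in\cG$ is invertible modulo $\cF$, with index $n_G$. By additivity, every $W\in\cW$ is invertible modulo $\cF$, and
\begin{equation}\label{index}
\chi(W)+\sigma(\ind W)=0.
\end{equation}

Let $\cQ$ consist of the morphisms of $\cB/\cF$ of the form $\alpha W^{-1}\beta$, where $W\in\cW$ and $\alpha,\beta$ are scalar matrices. It is closed under sums, adjoints and formation of matrices. It is also closed under products and contains the arrows, because
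\[
\alpha W^{-1}\beta\,\alpha'W'^{-1}\beta'=\begin{pmatrix}\alpha&0\end{pmatrix}\begin{pmatrix}W&-\beta\alpha'\\0&W'\end{pmatrix}^{-1}\begin{pmatrix}0\\\beta'\end{pmatrix},\qquad
\begin{pmatrix}1&-a\\0&1\end{pmatrix}^{-1}=\begin{pmatrix}1&a\\0&1\end{pmatrix}.
\]
Let $\cR_0$ be the preimage of $\cQ$ in $\cB$.

We call a morphism $f$ \emph{regular} if $fgf=f$ for some $g$, and we tacitly adjoin images of idempotents to our categories. For $F=(F_s)$, with $F_s\subseteq\cV_s^X$ and $\sum_s\dim F_s<\infty$, put $\dim F=(\dim F_s)\in\Z^{(S)}$. Both $F$ and $F^\perp$ are summands of $X$ in $\cR_0$.

\begin{prop}\label{local}
\begin{enumerate}
\item All morphisms of $\cQ$ and $\cR_0$ are regular, and $f^*f=0$ implies $f=0$ in both categories. The vertices are nonzero in $\cQ$, and every nonzero summand of an object of $\cQ$ is isomorphic to a vertex.
\item If $r\colon X\to X'$ in $\cR_0$ is invertible in $\cQ$, then $|X|=|X'|+\sigma(\ind r)$.
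\item Let $X,X'$ be nonempty, and let $F,F'$ be finite-dimensional summands of them as above. If $|X|-\sigma(\dim F)=|X'|-\sigma(\dim F')$, then $F^\perp\cong F'^\perp$ in $\cR_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q=\alpha W^{-1}\beta$. Over $\cQ$, elementary row and column operations transform the pencil
\[
L=\begin{pmatrix}W&\beta\\-\alpha&0\end{pmatrix}
\]
into $W\oplus q$. Since $L$ is decided, up to isomorphism
\[
L=\begin{pmatrix}tL&*\\0&K\end{pmatrix}=\begin{pmatrix}1&0\\0&K\end{pmatrix}\begin{pmatrix}tL&*\\0&1\end{pmatrix},
\]
with $tL\in\cI^*$ and with $K\in\cI$ torsion-free. In $\cQ$, the pencil $tL$ is a split epimorphism and $K$ is a split monomorphism. So $q$ is regular, and its cokernel is that of $K$. If $K\ne0$, then $(K\ \,z)$ is invertible for some column $z$, so the cokernel is the vertex labelling $z$.

(1) Taking $q=1-e$ for an idempotent $e$ gives the assertion about summands. The vertices are nonzero because each $\cV_s^v$ is infinite-dimensional. The morphisms in $\cF$ are regular, and $f$ is regular whenever some $f-fgf$ is. So $\cR_0$ is regular. In $\cR_0$, it is clear that $f^*f=0$ implies $f=0$. Consequently, if $g$ is a quasi-inverse of $f^*f$, then $f=fgf^*f$. Thus $f^*f\in\cF$ implies $f\in\cF$, which gives the same property for $\cQ$.

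(2) If $q$ is invertible, then $K=0$, so $L\in\cI^*$. Likewise $L^*\in\cI^*$, and hence $L\in\cW$. Subtract the equations \eqref{index} for $L$ and for $W$.

(3) By Proposition \ref{complete}(2), both $X$ and $X'$ can be mapped to the vertex $|X'|$ by members of the wall, with indices $\dim F-\dim F'$ and $0$. So there is $r\colon X\to X'$, invertible in $\cQ$, of index $\dim F-\dim F'$. Composing with the orthogonal projections gives a map $F^\perp\to F'^\perp$ of index zero. By (1), its kernel and image are orthogonal summands. Adding a morphism of $\cF$ which maps the kernel bijectively onto the complement of the image gives an isomorphism.
\end{proof}

\section{The realization theorem}

Let $\sM\neq0$ be as in Theorem \ref{main}. Choose a maximal proper order-ideal $\sN$, and an order-ideal $\sP$ which is minimal among those not contained in $\sN$. Put $\sP_0=\sP\cap\sN$ and $H=\sP\setminus\sP_0$. By refinement, $\sM=\sN+\sP$. Every proper order-ideal of $\sP$ lies in $\sP_0$. So each $h\in H$ generates $\sP$ as an order-ideal, and $\sP/\sP_0$ is simple.

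\begin{lem}\label{monoid}
\begin{enumerate}
\item If $y\in\sP_0$ and $h\in H$, then $h=h'+y$ for some $h'\in H$.
\item The semigroup $H$ is cancellative. Let $\Gamma$ be its group of differences, let $S=\sP_0$, and define $\sigma\colon\Z^{(S)}\to\Gamma$ on the basis by $\sigma(s)=(h+s)-h$. Then \emph{(I)} or \emph{(II)} holds.
\item If $h+y=h'+y'$, with $h,h'\in H$ and $y,y'\in\sN$, then there are $h_0\in H$, $a,b\in\sP_0$ and $c\in\sN$ with
\[
h=h_0+a,\qquad h'=h_0+b,\qquad y=b+c,\qquad y'=a+c.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $y\in\sP_0$ and $h=h'+y$, then automatically $h'\in H$. So the set $J$ of those $y\in\sP_0$ that lie below every element of $H$ is an order-ideal. Suppose $J\ne\sP_0$, and choose an order-ideal $I\subseteq\sP_0$ which is minimal strictly above $J$. By the hypothesis on simple subquotients, there is $y\in I\setminus J$ whose class lies below every nonzero element of $I/J$.

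Let $h\in H$. As $y\le nh$ for some $n$, refinement gives $y'\in I\setminus J$ with $h=y'+h'$, where $h'\in H$. Then $y\le y'+j$ for some $j\in J$. Since $j\le h'$, we get $y\le h$. Thus $y\in J$, a contradiction.

(2) In a separative monoid, $a+c=b+c$ implies $a=b$ whenever $c\le na$ and $c\le nb$ for some $n$ \cite[Lemma 2.1]{AGOP}. So $H$ is cancellative, and $\sigma(s)$ does not depend on $h$. By (1), $H$ is a union of cosets of $\im\sigma$. Its image in $\Gamma/\im\sigma$ is $(\sP/\sP_0)\setminus\{0\}$, and it generates that group. This image is a group or is isomorphic to $\Z_{>0}$, which gives (I) or (II).

(3) Refine the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to realize $\sM$. Indeed, any order-unit is then the class of a full projection in a matrix ring, and we can pass to the corner. We use induction on the number of order-ideals, starting with the zero ring. So let $A$ be a countable regular $k$-algebra with positive definite involution and $V(A)=\sN$. Apply Section 5 to the data of Lemma \ref{monoid}(2).

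If $\sP_0=0$, then $\sM=\sN\oplus\sP$ and $\sigma=0$. By Proposition \ref{local}, the monoid of isomorphism classes in $\cQ$ is $\{0\}\sqcup H=\sP$. So we may take $A\times\End_\cQ(v)$, for any vertex $v$. From now on assume $\sP_0\ne0$.

\smallskip
\emph{The ring.} Every finitely generated projective right $A$-module has the form $pA^n$ for a projection $p$, and so it carries the $A$-valued inner product $\xi^*\eta$. The letter $Y$ will denote such modules. For $s\in S=\sP_0$, choose $Y_s$ of class $s$. For a list $X$ of vertices, and a finite-dimensional summand $F$ of $X$, put
\[
\wh X=\bigoplus_s\cV_s^X\otimes_kY_s,\qquad\wh F=\bigoplus_sF_s\otimes_kY_s.
\]
These modules have $A$-valued inner products, and $\wh X=\wh F\oplus\wh F^\perp$. Each $F_s$ has an orthonormal basis, so $\langle\xi,\xi\rangle=0$ implies $\xi=0$. A morphism $r$ of $\cR_0$ induces an adjointable operator $\wh r$.

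Let $\cR$ be the category with objects $\wh X\oplus Y$, whose morphisms are the operators $\wh r+f$, where $r$ is in $\cR_0$ and $f$ is \emph{finite}. By this we mean that $f$ is an $A$-linear map between summands of the form $\wh F\oplus Y$, extended by zero on the orthogonal complement. The category $\cR$ is closed under adjoints, and $g^*g=0$ implies $g=0$ in it.

The finite morphisms form an ideal, and they are regular because $A$ is. The quotient of $\cR$ by this ideal is a quotient of $\cQ$, and in fact it equals $\cQ$. Indeed, by Proposition \ref{local}(1) a nonzero ideal of $\cQ$ contains the identity of a vertex $v$, whereas $\wh v$ is not finitely generated. Hence all morphisms of $\cR$ are regular. A summand which vanishes in $\cQ$ is isomorphic to some $Y$.

Fix a vertex $v_0$ and put $R=\End_\cR(\wh{v_0}\oplus A)$. This is a countable regular $k$-algebra. Its involution is positive definite, since a column over $R$ is a morphism of $\cR$. Let $V(\cR)$ be the monoid of isomorphism classes of summands of objects of $\cR$. We will show that $V(\cR)\cong\sM$, with $\wh{v_0}\oplus A$ corresponding to the order-unit $v_0+[A]$. It then follows that $V(R)\cong\sM$.

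\smallskip
\emph{The map $\sM\to V(\cR)$.} Proposition \ref{local}(3) gives isomorphisms
\begin{equation}\label{relations}
\wh u\oplus\wh v\cong\wh{u+v},\qquad\wh v\oplus Y_s\cong\wh{v+s}\qquad(u,v\in H,\ s\in\sP_0).
\end{equation}
Define $\Phi([Y])=[Y]$ and $\Phi(v+[Y])=[\wh v\oplus Y]$. By Lemma \ref{monoid}(3) and \eqref{relations}, this is a well-defined homomorphism $\Phi\colon\sM\to V(\cR)$.

\smallskip
\emph{Surjectivity.} Let $Z$ be a summand of an object of $\cR$. If $Z$ vanishes in $\cQ$, its class lies in $\Phi(\sN)$. Otherwise there are a vertex $v$ and a morphism $g\colon\wh v\to Z$ which is invertible in $\cQ$. By regularity, the kernel of $g$ is a summand vanishing in $\cQ$, so it lies in some $\wh F$. The restriction of $g$ to $\wh F^\perp$ is a split monomorphism whose cokernel vanishes in $\cQ$. Thus $Z\cong\wh F^\perp\oplus Y$ for some $Y$. By Proposition \ref{local}(3), $\wh F^\perp\cong\wh u$, where $u=v-\sigma(\dim F)\in H$.

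\smallskip
\emph{Injectivity.} The map $\Phi$ is injective on $\sN=V(A)$, and the elements of $\sN$ are exactly those whose images vanish in $\cQ$. So consider an isomorphism
\[
\wh r+f\colon\wh v\oplus Y\longrightarrow\wh{v'}\oplus Y'.
\]
Here $r$ is invertible in $\cQ$. Choose a finite-dimensional $F$ containing $\ker r$ such that $f$ vanishes on $\wh F^\perp$. Then $r$ maps $F^\perp$ bijectively onto $F'^\perp$ for a finite-dimensional $F'$, and $\ind r=\dim F-\dim F'$. By Proposition \ref{local}(2),
\[
u:=v-\sigma(\dim F)=v'-\sigma(\dim F')\in H.
\]
Our isomorphism maps $\wh F^\perp$ onto $\wh{F'}^\perp$. Passing to quotients gives an isomorphism of $A$-modules $\wh F\oplus Y\cong\wh{F'}\oplus Y'$. Therefore, in $\sM$,
\[
v+[Y]=u+[\wh F]+[Y]=u+[\wh{F'}]+[Y']=v'+[Y'].
\]
This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) A finitely generated conical refinement monoid has finitely many order-ideals, and its subquotients are again finitely generated. By \cite{Bro}, a finitely generated refinement monoid is separative, and each of its elements is a sum of prime elements. Here $p$ is \emph{prime} if $p\le a+b$ implies $p\le a$ or $p\le b$.

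In a simple subquotient, a nonzero prime $p$ lies below every nonzero element. If $p$ is an atom, refinement shows that the subquotient is $\N$. Otherwise $2p\le p$, and the nonzero elements form a group. So Theorem \ref{main} applies. For a finite quiver $E$, the monoid $V(L(E))$ is a finitely generated conical refinement monoid by \cite{AMP}.

(2) Apply Theorem \ref{main} to $\{0\}\sqcup\Gamma$, with the distinguished element as order-unit. A regular ring with this monoid is purely infinite simple, and its $K_0$-group is $\Gamma$.

(3) Take the monoid with generators $y,z,x_0,x_1,\dots$ and relations $x_n=x_{n+1}+y=x_{n+1}+z$. It is a stably finite, separative, conical refinement monoid \cite{AG}, and it is not cancellative because $y\ne z$. It has five order-ideals, and its simple subquotients are isomorphic to $\N$. So Theorem \ref{main} gives a stably finite $*$-regular ring which is not unit-regular.
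\end{proof}

\end{document}
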